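\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}

\title{\bfseries Null vector equations beyond Watts' for\\
all crossing probabilities in percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
G.\,M.\,T.~Watts found that the probability $\Pi_{hv}$ of a simultaneous
horizontal and vertical crossing in critical percolation solves a fifth order
differential equation. Flohr and M\"uller-Lohmann traced its third order factor
to a null vector at $c=-24$. Both results concern a single cross ratio.

We prove that every crossing probability of every conformal polygon obeys, at
each vertex, the equation of a singular vector in the Verma module with
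$c=h=0$. Watts' level five equation holds for the probability that one cluster
touches all sides of an $n$-gon, for every $n\ge4$. In a rectangle, the
probability of at least $k$ crossing clusters obeys the equation of level
$(2k-1)(3k-1)$, and the $k$-th factorial moment of their number obeys that of
level $(k+1)(3k+2)/2$. Both levels are the lowest possible.
\end{abstract}

\section{A brief review of crossing probabilities and null vectors}

We consider critical site percolation on the triangular lattice, in which
hexagons of mesh $\delta$ are open or closed independently with probability
$1/2$. A conformal polygon is a Jordan domain whose boundary is cut into sides
by vertices $x_1,\dots,x_n$, $n\ge4$. For a set $T$ of sides without a common
point, let $N_T$ be the number of open clusters that touch the sides in $T$ and
no others. A \emph{crossing event} is an event determined by the numbers
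$\min(N_T,K)$ for some fixed $K$. This includes all Boolean combinations of open
and closed crossings between disjoint arcs, as studied by Langlands et
al.~\cite{LPS}, and the event that exactly $k$ clusters cross.

The probabilities of these events and the moments of the $N_T$ have conformally
invariant limits as $\delta\to0$ \cite{Smirnov,CN}. We regard a limit as a
M\"obius invariant function $F$ of real $x_i$. Given a vertex $x$, let the
Virasoro mode $L_{-m}$, $m\ge1$, act on functions by
\begin{equation}\label{modes}
 -\sum_{x_i\ne x}(x_i-x)^{1-m}\partial_{x_i}
 =\sum_i z_i^{m+1}\partial_{z_i},\qquad z_i=\frac1{x_i-x}.
\end{equation}
Each vector $v$ of the Verma module $V$ with $c=h=0$ then defines a function
$F[v]$, with $F[|0\rangle]=F$. If $v$ is singular, $F[v]=0$ is the \emph{null
vector equation} of $v$ at $x$.

The singular vectors of $V$ are known \cite{FF,IK}. Put
$h_s=h_{(1,s)}=(s-1)(s-2)/6$. For $s\ge1$, the Verma module of weight $h_s$ has a
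singular vector at level $s$, created by an operator $\cO_s=L_{-1}^s+\cdots$.
Since $h_s+s=h_{s+3}$ and $h_1=h_2=0$, we can form, for $p=3j+\ve$ with $j\ge0$
and $\ve\in\{0,1\}$, the singular vector
\begin{equation}\label{chi}
 \chi_p=\cO_{p+1}\cO_{p-2}\cdots\cO_{1+\ve}|0\rangle
 \quad\text{of level}\quad \ell(p)=\frac{(p+2)(p+3)}6 .
\end{equation}
Up to scalars, these are all the singular vectors of positive level. Their levels
are the pentagonal numbers:
\[
\begin{array}{|l||c|c|c|c|c|c|c|c|}\hline
p&0&1&3&4&6&7&9&10\\ \hline
\ell(p)&1&2&5&7&12&15&22&26\\ \hline
\end{array}
\]
By (\ref{chi}), the equation of $\chi_p$ implies that of $\chi_{p+3}$.

Earlier work connects percolation with null vectors in the following ways.
\begin{itemize}
\item[(1.)] Cardy \cite{Cardy92} obtained the horizontal crossing probability
$\Pi_h$ from level two, and Smirnov \cite{Smirnov} proved the formula. Level two
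also governs polygons with alternating boundary conditions \cite{DubEuler,FK}.
\item[(2.)] Watts \cite{Watts} chose level five because its equation has a
solution with the behavior required of $\Pi_{hv}$. His formula was proved in
\cite{DubWatts,SW}. Maier \cite{Maier} noticed that the mean number of crossing
clusters \cite{Cardy00,HS} solves the same equation. The proofs compute these
functions, and the equation is verified on the answer.
\item[(3.)] The functions $1,\Pi_h,\Pi_{hv}$ span the kernel of a third order
factor of Watts' operator \cite{Watts,KZ}. Flohr and M\"uller-Lohmann \cite{FML}
identified this factor, up to conjugation by powers, with a level three null
vector at $c=-24$. They left open what role level five plays at $c=0$.
\item[(4.)] Simmons, Kleban and Ziff \cite{SKZ} recovered the three known
formulas by integrating correlators of the weight one field $\phi_{(1,4)}$.
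Ridout \cite{Ridout} proposed a module for Watts' field, and Simmons
\cite{Simmons} treated hexagons by the Coulomb gas. These derivations assume
the rules of conformal field theory.
\end{itemize}
Cai \cite{Cai} has recently derived the connectivities of four boundary
\emph{points} rigorously. For several clusters crossing between \emph{arcs},
Cardy \cite{Cardy98} gave the exponents in long rectangles. We know of no earlier
null vector equation for the probability of $k\ge2$ crossing clusters, or for
Watts' event with more than four sides. The idea of integrating weight one
densities, on which we build, is that of \cite{SKZ}.

Besides the FKG and BK inequalities, we use two facts about the model.
\begin{itemize}
\item[(P1)] Cut the boundary at an even number of points $z_i$ into arcs that
are alternately open and closed. The probability that the interfaces link the
$z_i$ in a given pattern converges to a smooth, M\"obius invariant solution of
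the \emph{level two system}
\begin{equation}\label{bpz}
 D_jZ:=\Big(\frac32\partial_j^2+\sum_{i\ne j}\frac{\partial_i}{z_i-z_j}\Big)Z=0
 \qquad\text{for all }j .
\end{equation}
This holds along simply connected lattice domains that converge, with their
marked points, in the Carath\'eodory sense. See \cite{CN,DubEuler},
\cite[Prop.~6.2]{Karrila} and \cite[Thm.~B.1]{LPW}. (The extra condition on
marked points needed for convergence of curves does not affect the
probabilities, by the Russo--Seymour--Welsh estimate.)
\item[(P2)] At a straight boundary, a half annulus with radii $r<R$ is crossed
by two alternating arms with probability $O(r/R)$, and by three with probability
$O((r/R)^2)$. One arm has probability $O((r/R)^\beta)$ for some $\beta>0$, also
at a corner \cite{Nolin}.
\end{itemize}

\section{The higher Watts equations}

Our result is the following.

\begin{theorem}\label{main}
\begin{itemize}
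\item[(a)] The probability of any crossing event satisfies a null vector
equation at each vertex. The level is bounded in terms of $n$ and $K$.
\item[(b)] Let $I_1,\dots,I_q$ be boundary arcs with disjoint interiors. Assume
that $q\ge4$, or that $q\ge2$ and the arcs are disjoint. The mean number
$W(I_1,\dots,I_q)$ of open clusters touching all of them satisfies the equations
of levels five and seven at every endpoint.
\item[(c)] Let $N$ be the number of open clusters joining two opposite sides of
a conformal rectangle, and let $k\ge1$. The lowest level whose equation is
satisfied is
\[
 (2k-1)(3k-1)\ \text{ for }\ \PP(N\ge k),\qquad
 \frac{(k+1)(3k+2)}2\ \text{ for }\ \EE\binom Nk .
\]
\end{itemize}
\end{theorem}

For $q\ge3$ at most one cluster can touch all the arcs, so $W$ is a probability.
The four sides of a rectangle give $W=\Pi_{hv}$. The two series in (c) are
$2,15,40,\dots$ and $5,12,22,\dots$. They begin with the equations of Cardy and
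Watts.

We will write each of these quantities as an integral over the points where
clusters first or last touch a side. An induction on the number of integrals
ending at $x$ reduces $F[\chi_p]$ to solutions of (\ref{bpz}) with a forbidden
scaling exponent. We therefore begin with that system.

\subsection{Solutions of the level two system}

We describe collisions of points in the usual charts \cite{FM}. A chart belongs
to a family of groups $B$ of consecutive points, any two of them nested or
disjoint. Let $t_B$ be the diameter of $B$, divided by that of the next larger
group if there is one. The coordinates are the $t_B$ and the positions and shapes
of the groups. Each difference $z_i-z_j$ is a monomial in the $t_B$ times a
nonvanishing analytic function.

Call a function \emph{regular} if in each chart it is a finite sum of terms
\begin{equation}\label{reg}
 \prod_B t_B^{\alpha_B}(\log t_B)^{i_B}\times(\text{analytic function}).
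\end{equation}
The powers of $t_B$ and $\log t_B$ that occur can then be read off at generic
points of the face $t_B=0$.

\begin{lemma}\label{lreg}
A smooth solution $f$ of (\ref{bpz}) on $z_1<\dots<z_n$ continues analytically
along every path of distinct complex points, and is regular.
\end{lemma}

\begin{proof}
This is the classical argument for regular singularities. For
$\sigma\subset\{1,\dots,n\}$ put $f_\sigma=(\prod_{i\in\sigma}\partial_i)f$.
Removing repeated derivatives by (\ref{bpz}), we find by induction on the order
that $\partial_jf_\sigma=\sum_{\sigma'}a_{j\sigma\sigma'}f_{\sigma'}$. Here
$a_{j\sigma\sigma'}$ is a homogeneous polynomial of degree
$|\sigma|+1-|\sigma'|$ in the $(z_i-z_l)^{-1}$. So $f$ continues along all paths,
and its branches span a space of dimension at most $2^n$.

In a chart, the monodromies around the hyperplanes $t_B=0$ commute. Their Jordan
decomposition gives (\ref{reg}), with coefficient functions that are holomorphic
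off these hyperplanes. If $d$ is the least distance between the points, the norm
of the vector $(d^{|\sigma|}f_\sigma)_\sigma$ has logarithmic differential
$O(|dz|/d)$. When $t_B$ alone moves near a generic point of its hyperplane, this
is $O(|dt_B/t_B|)$. Hence the coefficient functions have at most poles, which we
absorb in the exponents.
\end{proof}

Put $\Delta(z)=\prod_{i<j}(z_j-z_i)^{1/3}$, a well known solution of (\ref{bpz}).
The next lemma is the selection rule on which everything rests. Chen, Huang and
Wu \cite{CHW} have classified such exponents for all $\kappa\in(0,8)$. We include
a short proof of our case, whose first step follows \cite{DubEuler,FK}.

\begin{lemma}\label{lsel}
Let $f\ne0$ be a translation invariant solution of (\ref{bpz}) in $n$ variables,
homogeneous of degree $h$. Then $h=\nu(\nu-1)/6$ for an integer $\nu$ with
$0\le\nu\le n$ and $\nu\equiv n\pmod2$. If $n=3$ and $h=1$, then $f$ is a
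multiple of $\Delta$.
\end{lemma}

\begin{proof}
For $n\le1$, $f$ is constant. For $n\ge2$, put $t=z_{i+1}-z_i$ and
$\xi=(z_i+z_{i+1})/2$. Then
\[
 D_i+D_{i+1}=3\partial_t^2+\frac2t\partial_t+\cdots,\qquad
 D_i-D_{i+1}=\frac1t\partial_\xi-3\partial_\xi\partial_t+O(t).
\]
The terms omitted from the sum are analytic and even in $t$, and contain no
$\partial_t$. The indicial roots are $0$ and $1/3$. By Lemma \ref{lreg} we thus
have $f=A+t^{1/3}A'$ near $t=0$, with $A,A'$ analytic and even in $t$, and $A$
determined by $A_0=A|_{t=0}$. The difference of the two equations gives
$\partial_\xi A_0=0$. The other equations, at order $t^0$, then say that $A_0$
solves (\ref{bpz}) in the remaining $n-2$ variables. It is translation invariant
of degree $h$. If $A_0\ne0$ for some $i$, we conclude by induction.

Otherwise $P=f/\Delta$ is analytic and symmetric in $z_i,z_{i+1}$ near each wall
$z_i=z_{i+1}$. The half twists around these walls generate the braid group, so
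$P$ is single valued and symmetric. It extends across the generic points of the
diagonals, and hence to $\mathbb C^n$ by Hartogs' theorem. Being homogeneous, it
is a polynomial, and
\[
 \frac32\partial_1^2P+\sum_{i\ne1}\frac{\partial_1P-\partial_iP}{z_1-z_i}=0 .
\]
Let $e$ be its total degree and $d$ its degree in $z_1$. We expand in $1/z_1$ and
use $\sum_i\partial_iP=0$ and $\sum_iz_i\partial_iP=eP$. The coefficient of
$z_1^{d-2}$ gives
\[
 \tfrac32d(d-1)+(n-1)d-(e-2d)=0 .
\]
By symmetry $e\le nd$, so $d(3d-1)\le0$ and $d=0$. Thus $f$ is a multiple of
$\Delta$, and $\nu=n$. For $n=3$ and $h=1$ only this case can occur.
\end{proof}

We also need the standard fact that null vectors at different points are
compatible. We use the coordinates $z_i$ of (\ref{modes}), in which $x$ lies at
infinity, and write $X_f=\sum_if(z_i)\partial_i$.

\begin{lemma}\label{ldesc}
Let $G$ be smooth and invariant under translations and dilations, with $D_jG=0$
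for one index $j$. Then $G[\chi_p]$ is translation invariant, homogeneous of
degree $\ell(p)$, and annihilated by $D_j$.
\end{lemma}

\begin{proof}
For a Laurent series $f=\sum f_mz^{m+1}$ at infinity, put $L(f)=\sum f_mL_{-m}$.
Then $[L(f),L(g)]=L(fg'-f'g)$. For polynomials $f$ we have $G[L(f)v]=X_fG[v]$.
This is (\ref{modes}) for $f=z^{m+1}$, $m\ge1$, and it follows from the
invariance of $G$ for $f=1$ and $f=z$. Taking $v=\chi_p$ gives the first two
claims.

Put $w=z_j$ and $\tau=(z-w)^{-1}$, so that $L(\tau)=\sum_{i\ge0}w^iL_{i+2}$. For
a polynomial $f$, direct differentiation gives
\[
 [D_j,X_f]=2f'(w)D_j+X_{\tilde f},\qquad
 \tilde f=\big(f'-2f'(w)\big)\tau+\big(f-f(w)\big)\tau^2 ,
\]
where $\tilde f$ is a polynomial with $\tilde f(w)=\frac32f''(w)$. Let
$R(v)=D_jG[v]-G[L(\tau)v]$. Since $X_f$ also differentiates $w$,
\[
 G[L(f)L(\tau)v]=X_f\big(G[L(\tau)v]\big)-f(w)\,G[L(\tau^2)v].
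\]
Together with $\tilde f+f(w)\tau^2-(\tau f'-\tau'f)=-2f'(w)\tau$, this yields
\[
 R(L(f)v)=\big(X_f+2f'(w)\big)R(v).
\]
As $R(|0\rangle)=0$, we get $R=0$ on $V$. Finally $L(\tau)\chi_p=0$, so
$D_jG[\chi_p]=0$.
\end{proof}

\subsection{Marked observables}

By conformal invariance we may work in an equilateral triangle bounded by rows of
hexagons. Its corners need not be vertices of the polygon. Let $\varphi$ map it
conformally to the upper half plane.

Declare some vertices to be \emph{switches}, and assign to each side a number of
\emph{marks}, $m$ in total. A mark is placed at a boundary point $u$ shared by
two hexagons. It stands for the \emph{triple} made of $u$ and its two lattice
neighbors on the boundary. The triple bounds two \emph{short arcs}, each an edge
of one of the two hexagons.

The switches and the points of the triples must be even in number. They cut the
boundary into arcs, which we label alternately open and closed. Two arcs with the
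same label are \emph{joined} if a path of that color connects them. The resulting
\emph{classes} of arcs determine the link pattern of the interfaces, and the open
classes alone suffice for this.

Fix a set $\cA$ of link patterns. The \emph{marked observable} $Y$ is the number
of placements of the marks for which the pattern lies in $\cA$. The marks keep
their order, and stay at least $3\delta$ from each other and from the vertices
and corners. We call $Y$ \emph{admissible} if every pattern in $\cA$ has the
following properties.
\begin{itemize}
\item[(A1)] No link joins two points of one triple.
\item[(A2)] At least four links leave any group of two or more consecutive marks
on one side.
\item[(A3)] At least two links leave any group made of a vertex and one or more
consecutive marks next to it.
\end{itemize}
If $i$ links leave a group, then $i-1$ alternating arms cross the half annulus
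around it. An auxiliary point inside a side automatically satisfies (A3), by
(A1) and (A2).

Let $Z$ be the limiting probability of $\cA$ given by (P1), with the points of
the triples at macroscopic distances. Let one triple shrink to $u$, with diameter
$t$, and expand $Z$ by Lemma \ref{lreg}. Take an exponent $\alpha$ of least real
part and the highest power of $\log t$ that accompanies it. Freeze $u$ and the
other points. At leading order, (\ref{bpz}) says that $t^\alpha$ times the
coefficient is a translation invariant solution in the three points. By Lemma
\ref{lsel}, $\alpha$ is $0$ or $1$. By (A1) and (P2), $Z=O(t)$. So $\alpha=1$,
there is no logarithm, and the leading term is proportional to $\Delta$ of the
triple.

We say that the triple is \emph{fused} when we divide by $\Delta$ and let $t\to0$.
Fusing a set $S$ of triples gives a regular function $\rho_S$, and fusing all of
them gives $\rho$. If the triples are $w^{1},\dots,w^{m}$, with diameters $t_i$,
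then
\begin{equation}\label{fuse}
 Z=\rho\prod_i\Delta(w^{i})+o\Big(\prod_it_i\Big).
\end{equation}
The error is uniform in the shapes of the triples. Indeed, the proof of Lemma
\ref{lsel} shows that collisions of two points produce neither negative powers
nor logarithms.

\begin{lemma}\label{lint}
There is a constant $\gamma>0$ such that every admissible observable satisfies
\[
 \lim_{\delta\to0}\EE Y=\gamma^m\int\rho\;du_1\cdots du_m ,
\]
where the marks run in order over their sides, in the half plane.
\end{lemma}

\begin{proof}
Let $P_\delta(u)$ be the probability that the placement $u$ gives a pattern in
$\cA$. We first bound it. Count the corners among the vertices, and take a chart
in which $B$ contains $m_B$ marks and at most one vertex. Each mark has two arms
out to its nearest neighbor, at a distance of order $\prod_{B\ni u_i}t_B$. The
half annuli around the marks and groups are disjoint, so (P2) gives
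\begin{equation}\label{bound}
 P_\delta(u)\le C\delta^m\prod_Bt_B^{\,b_B-m_B}.
\end{equation}
Here $b_B=\beta$ if $B$ contains a vertex, and $b_B=2$ if not. In these two cases
the volume element contains $t_B^{m_B-1}dt_B$ and $t_B^{m_B-2}dt_B$,
respectively. So $\delta^{-m}P_\delta$ has an integrable majorant.

Now fix distinct $u_i$, away from the vertices and corners, and a small $r>0$. By
(A1), a pattern in $\cA$ requires the following event $E_i$ for each $i$. The two
hexagons at $u_i$ have the colors of their short arcs, and the interface starting
between them reaches distance $r$ before it returns to the boundary. By (P2),
$\PP(E_i)=O(\delta/r)$.

Reveal the hexagons along these $m$ pieces of interface. What remains is
percolation in a slit domain with alternating boundary conditions. Each triple
has been replaced by the tip and the two feet of a slit. For fixed $r$ these
domains form a precompact family. By (P1), the conditional probability of $\cA$
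therefore differs from $Z$, taken at the conformal images of the points, by an
amount that tends to zero uniformly with $\delta$. (If an arc of a slit
degenerates, both quantities tend to zero by the one arm estimate.)

Remove the $i$-th slit alone from a half plane, and uniformize by a map tangent
to the identity at infinity. Let $\Delta_i=O(r)$ be the value of $\Delta$ at the
image of its triple. The uniformizing map of the slit triangle factors through
this map near $u_i$. By reflection, the other factor is analytic in a fixed
neighborhood of $u_i$, and we may normalize it to tend to $\varphi$ as $r\to0$.
So (\ref{fuse}) gives, uniformly in the slits,
\[
 Z=\tilde\rho(u)\prod_i\Delta_i+o(r^m),\qquad
 \tilde\rho(u)=\rho(\varphi(u))\prod_i|\varphi'(u_i)| .
\]
The slits are independent. The number
$\gamma(\delta,r)=\delta^{-1}\EE[\Delta_i;E_i]$ is bounded, and by lattice and
color symmetry it depends on nothing but $\delta$ and $r$. Hence
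\[
 \lim_{r\to0}\limsup_{\delta\to0}
 \big|\delta^{-m}P_\delta(u)-\gamma(\delta,r)^m\tilde\rho(u)\big|=0 .
\]
By a diagonal argument and dominated convergence, every sequence $\delta\to0$ has
a subsequence along which the lemma holds, with one $\gamma\ge0$ for all
observables. The mean number of crossing clusters is an admissible observable
with two marks (Section \ref{events}), and it has a positive limit \cite{HS}.
This fixes $\gamma$.
\end{proof}

We must also move differential operators through these integrals. Let $X_f$ act
on a fused point with weight one, that is, by $\rho\mapsto\partial_u(f(u)\rho)$.
On the endpoints of a range of integration, let it act as on any other point.

\begin{lemma}\label{lcomm}
The integrals of $\rho_S$ over fused points, between given vertices or auxiliary
points, are smooth in the remaining variables. Fusing a further triple, and
integrating fused points, both commute with products of operators $X_f$, provided
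each $f$ is smooth near that triple or range of integration.
\end{lemma}

\begin{proof}
The half annuli used for (\ref{bound}) bound $\rho_S$ by
$C\prod t_B^{b_B-m_B}$ when only fused points, vertices and auxiliary points
collide. Since $\rho_S$ is regular, all its exponents at these faces have real
part at least $b_B-m_B$.

A smooth family of diffeomorphisms $\psi$ of the boundary acts smoothly in the
charts and multiplies each $t_B$ by a positive function. Derivatives of the
pullback $\psi^*\rho_S$ in the parameters of the family thus have integrable
majorants with the same exponents. The same holds for the terms and the remainder
of its expansion in a further triple. We may therefore differentiate under all
integrals and limits, and smoothness follows by moving the given points with such
a family.

Fusion commutes with $\psi^*$ because $\Delta(\psi(w))/\Delta(w)\to\psi'(u)$.
Integration commutes with $\psi^*$ by a change of variables. Now let $\psi$ be a
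composition of flows of the fields $f$, cut off near their singularities, and
differentiate.
\end{proof}

\subsection{The null vector at a vertex}

\begin{theorem}\label{marked}
Let $F=\lim\EE Y$ for an admissible observable $Y$. Suppose that the two sides
meeting at the vertex $x$ carry $j$ marks in total. Put $\ve=1$ if $x$ is a
switch, and $\ve=0$ if not. Then $F[\chi_{3j+\ve}]=0$ at $x$.
\end{theorem}

\begin{proof}
Choose auxiliary points $r=(r_-,r_+)$ on the two sides, and let $U$ be the arc
between them that contains $x$. Let $S$ consist of some number of the marks
nearest to $x$ on each side. Let $y=(y_1,\dots,y_{n'})$ list the points of all
other triples, not fused, and the switches other than $x$. Place these outside
$U$ and define
\[
 G_S(x,r,y)=\int\rho_S\,du ,
\]
where the marks of $S$ run in order over their respective halves of $U$. We prove
by induction on $|S|$ that
\begin{equation}\label{claim}
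 G_S[\chi_p]=0,\qquad p=3|S|+\ve .
\end{equation}

First, $\Theta=G_S[\chi_p]$ does not depend on $r$. To see this, take a smaller
arc $U'$ with endpoints $r'$, and sort the placements by the set $S'$ of marks
that lie in $U'$. Then $G_S(x,r,y)-G_S(x,r',y)$ is a sum over proper subsets
$S'$ of $S$, empty if $S=\emptyset$. The term for $S'$ is obtained from $G_{S'}$,
taken with endpoints $r'$, by fusing the triples of $S\setminus S'$ and
integrating them over $U\setminus U'$. By induction and (\ref{chi}),
$G_{S'}[\chi_p]=0$. The vector fields in (\ref{modes}) are smooth away from $x$,
so Lemma \ref{lcomm} carries this equation over to each term. Thus
$\Theta(x,r,y)=\Theta(x,r',y)$.

Next, $Z$ is M\"obius invariant and satisfies the level two equation at each
$y_i$. The vector fields involved are smooth on $U$. By Lemma \ref{lcomm}, $G_S$
has the same two properties, with $x$ and $r_\pm$ included in the sum in
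(\ref{bpz}). These equations are M\"obius covariant, so we may send $x$ to
infinity, where its term drops out. By Lemma \ref{ldesc}, $\Theta$ satisfies the
same level two equations, is translation invariant, and has degree $\ell(p)$. As
it does not depend on $r$, it solves (\ref{bpz}) in the $n'$ variables $y$ alone.

Now count points. The function $Z$ has an even number $n'+3|S|+\ve$ of arguments,
so $n'\equiv p\pmod 2$. But the only non-negative solution of
$\nu(\nu-1)/6=\ell(p)$ is $\nu=p+3$, which has the opposite parity. Lemma
\ref{lsel} forces $\Theta=0$, and (\ref{claim}) is proved.

Finally, sort the integral of Lemma \ref{lint} by the set $S$ of marks in $U$.
Each term comes from some $G_S$ with $|S|\le j$, by fusing the other triples and
integrating them outside $U$. By (\ref{claim}), (\ref{chi}) and Lemma
\ref{lcomm}, each term satisfies the equation of $\chi_{3j+\ve}$. So does their
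sum $F$, which does not depend on $r$.
\end{proof}

\subsection{Crossing events as marked observables}\label{events}

In each construction below we mark first or last contacts of open clusters with
sides. Moving towards such a contact from outside the cluster, we meet a long
open arc, a closed short arc, an open short arc on the hexagon of contact, and a
long closed arc. We always require that \emph{the open short arcs of each marked
cluster form a class by themselves}. A short arc belongs to a single hexagon. The
requirement thus says exactly that the marked hexagons lie in one cluster, which
touches no other open arc. In particular, the marked clusters are distinct.

Admissibility is checked in the same way each time. A short arc that formed a
class alone would violate the requirement, so (A1) holds. The marks of each
cluster will lie on sides without a common point, which gives (A3). When a side
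carries several marks, the middle point of each will be linked to a mark on
another side. A group of $i\ge2$ marks then has $i$ such links. By planarity its
two outermost points are also linked outside the group, which gives (A2).

The restriction to distances of at least $3\delta$ does not change the limits. A
mark within distance $\theta$ of a vertex or corner requires one arm, and has
probability $O(\theta^\beta)$. Elsewhere, two marks within $3\delta$ of each
other require three arms to distance $\theta$, and have total probability
$O(\delta/\theta^2)$. All counts are bounded by a power of the number of
macroscopic clusters, whose moments are bounded by the BK inequality.

\paragraph{Proof of Theorem \ref{main}(a).}
Use no switches. Mark the first and last contact of each chosen cluster on each
side that it touches. The boundary is labelled closed between these two marks and
open elsewhere. A long closed arc is screened by its own cluster, so no other
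marked cluster touches it. The class requirement therefore fixes the set $T$ and
the extreme contacts of each cluster. By summing over the finitely many orders of
the marks, we can count tuples of distinct clusters with prescribed sets $T$.

If $|T|\ge3$, then $N_T\le1$, so $\mathbf 1\{N_T\ge1\}=N_T$. If $|T|=2$, the
clusters counted by $N_T$ are linearly ordered. Two marked ones are consecutive
exactly when the two long open arcs between them are not joined, and this is a
condition on the link pattern. So we can count the runs of $k$ consecutive
clusters. Their number is $R_k=\max(N_T-k+1,0)$, and
$\mathbf 1\{N_T\ge k\}=R_k-R_{k+1}$.

The indicator of a crossing event is a linear combination of products of such
indicators over distinct sets $T$. Up to negligible terms, it is thus a linear
combination of admissible observables, with a number of marks bounded in terms of
$n$ and $K$. Theorem \ref{marked} and (\ref{chi}) give the claim. \qed

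\paragraph{Proof of Theorem \ref{main}(b).}
Let $I_i=[a_i,b_i]$ be arcs with disjoint interiors and no point common to all.
Mark the first contact $u_i$ of the cluster with each $I_i$, and make each $a_i$
a switch. The long open arcs run from $a_i$ to $u_i$. This represents $W$ as an
admissible observable. The mirror construction marks last contacts and has its
switches at the $b_i$.

Suppose that $x$ is an endpoint of only one arc. In one representation
$(j,\ve)=(1,0)$ at $x$, and in the other $(j,\ve)=(1,1)$. Theorem \ref{marked}
gives the equations of $\chi_3$ and $\chi_4$, whose levels are five and seven.

If $x$ is shared by $I_1$ and $I_2$, then $q\ge4$, and inclusion and exclusion
gives
\[
 W(I_1,I_2,I_3,\dots)=W(I_1,I_3,\dots)+W(I_2,I_3,\dots)-W(I_1\cup I_2,I_3,\dots).
\]
Each term has at least three arcs, so they have no common point. The first two
terms fall under the previous case. The last does not depend on $x$, so it
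satisfies the equation of $L_{-1}|0\rangle$. Both $\chi_3$ and $\chi_4$ are
descendants of this vector \cite{FF,IK}. \qed

\paragraph{The equations in Theorem \ref{main}(c).}
Let the clusters cross from the left side $I$ to the right side $J$, and order
them from bottom to top. Label the top and bottom sides closed.

For $\PP(N\ge k)$, mark both extreme contacts of $k-1$ clusters with $I$ and with
$J$. All four vertices are switches. The long open arcs form $k$ pairs facing
each other. We require that the top pair be joined and that no other pair be
joined. The marked clusters are then the lowest $k-1$, and one more lies above
them. So there is one valid placement if $N\ge k$, and none otherwise. At each
vertex $j=2k-2$ and $\ve=1$. Hence $p=6k-5$ and $\ell(p)=(2k-1)(3k-1)$.

For $\binom Nk$, choose any $k$ clusters and go through them from the top down.
For the first, mark its lowest contacts with $I$ and $J$. For the second, mark
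its highest contacts, and continue alternately. The labels along $I$ and $J$ are
then consistent, and they are closed at the top. The bottom vertices are switches
if $k$ is odd. Valid placements correspond bijectively to sets of $k$ crossing
clusters. At a top vertex $j=k$ and $\ve=0$. Hence $p=3k$ and
$\ell(p)=(k+1)(3k+2)/2$. The double transpositions of the vertices preserve the
cross ratio, so the same equation holds at all four vertices.

\subsection{The lowest levels}\label{lowest}

It remains to show that the levels in (c) cannot be lowered. For a function of
the cross ratio, $F[\chi_p]=0$ is an ordinary differential equation of order
$\ell(p)$. When another vertex comes within a small distance $y$ of $x$, the mode
$L_{-m}$ acts at leading order as $-y^{1-m}\partial_y$. For this action, the
projection formula of Feigin and Fuchs \cite{FF,IK} reads
\[
 \cO_s\,y^{H-h_s}=(-1)^s\prod_{i=0}^{s-1}(H-h_{s-2i})\;y^{H-h_s-s}.
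\]
So the equation is Fuchsian, and each factor $\cO_s$ of (\ref{chi}) contributes
the exponents $h_s,h_{s-2},\dots,h_{2-s}$. For $p=3$ this gives Watts' exponents
$0,0,\frac13,1,2$.

All exponents lie in $\frac13\mathbb Z_{\ge0}$. We have $h_s=0$ only for $s=1,2$,
and $h_s=\frac13$ only for $s=0,3$. For $p=3j+\ve$ it follows that
\begin{equation}\label{mult}
 0\ \text{has multiplicity}\ j+1,\qquad
 \tfrac13\ \text{has multiplicity}\ j+\ve .
\end{equation}
Recall that a solution with leading term $t^H(\log t)^i$ requires the exponent
$H$ to have multiplicity at least $i+1$.

Turn the rectangle so that it is $[0,L]\times[0,1]$ and $N$ counts vertical
crossings. As $L\to\infty$, the local coordinate $t$ at the singular point is of
order $e^{-\pi L}$. Divide the rectangle into pairs of unit squares.
Independently and with limiting probability $1/4$, a pair has an open vertical
crossing in its first square and a closed one in its second. Different such pairs
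give different clusters. Hence $\PP(N<k)\to0$, and $\EE\binom Nk\ge cL^k$ for
large $L$. By (\ref{mult}), an equation for $\EE\binom Nk$ needs $j\ge k$. Thus
$p\ge3k$.

For the tail probability we claim that, for large $L$,
\begin{equation}\label{lower}
 \PP(N<k)\ge cL^{2k-2}e^{-\pi L/3}.
\end{equation}
Let $\Gamma_0$ be the left side, counted as closed. Let $\Gamma_{i+1}$ be the
leftmost vertical crossing to the right of $\Gamma_i$ that has the opposite
color. Given $\Gamma_i$, the configuration to its right is unbiased. Choose
multiples of three $0=a_0<a_1<\dots<a_{2k-2}\le L-3$, and suppose that $\Gamma_i$
lies within distance one of the vertical line through $a_i$. Then $\Gamma_{i+1}$
lies within distance one of the line through $a_{i+1}$ if three things happen:
\begin{itemize}
\item a path of the color of $\Gamma_i$ joins $\Gamma_i$ to that line;
\item the unit square to the left of the line is crossed vertically in the same
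color;
\item the unit square to its right is crossed vertically in the opposite color.
\end{itemize}
By FKG, independence and Cardy's formula, this has probability at least
$c\,e^{-\pi(a_{i+1}-a_i)/3}$. Finally, a closed path joins $\Gamma_{2k-2}$ to the
right side with probability at least $c\,e^{-\pi(L-a_{2k-2})/3}$. Then
$\Gamma_{2k-1}$ does not exist, so $N<k$. Different choices of the $a_i$ give
disjoint events, and their number is of order $L^{2k-2}$. This proves
(\ref{lower}).

Constants solve every null vector equation. So if $\PP(N\ge k)$ solves that of
$\chi_p$, then $\PP(N<k)$ does too. It tends to zero and obeys (\ref{lower}), so
its leading term is $t^{1/3}(\log t)^i$ with $i\ge2k-2$. By (\ref{mult}) we need
$j+\ve\ge2k-1$, and thus $p\ge6k-5$. This completes the proof of Theorem
\ref{main}. \qed

\section*{Comments on the proposals at $c=-24$ and $c=0$}

The level three equation at $c=-24$ found in \cite{FML} describes $\Pi_h$ and
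$\Pi_{hv}$, but it cannot describe two crossing clusters. In Section \ref{lowest}
we found
\[
 \PP(N\ge k)=1-a\,t^{1/3}(\log t)^i+\cdots,\qquad a\ne0,\quad i\ge2k-2 .
\]
On the span of the branches of this function, the monodromy around $t=0$ has the
eigenvalue $1$. It also has a Jordan block of size at least $2k-1$ with
eigenvalue $e^{2\pi i/3}$. A prefactor $t^\mu(1-t)^{\mu'}$, as used in
\cite{FML}, only multiplies the monodromy by a scalar. So with any such
prefactor, a linear equation with rational coefficients for $\PP(N\ge k)$ has
order at least $2k$. In particular, no level three null vector, at any central
charge, yields $\PP(N\ge2)$ in this way.

At $c=0$, on the other hand, the level five vector does vanish in Watts'
correlators, with any number of further vertices. This answers the question of
\cite{FML} as far as these correlation functions are concerned. Ridout's module
\cite{Ridout} for Watts' field sets the level five vector to zero and keeps the
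level seven vector, for reasons of fusion. Theorem \ref{main}(b) shows that the
probabilities $W$ do not detect the level seven vector either.

\section{Conclusion and perspective}

We have derived from the lattice model a null vector equation at $c=0$ for every
crossing probability of every conformal polygon. The equations of Cardy and Watts
are the first cases of a single rule. If $j$ contact points are integrated up to
a vertex, and $\ve$ records whether the boundary condition changes there, then
the singular vector of level $(3j+\ve+2)(3j+\ve+3)/6$ vanishes. For the tail
probabilities and factorial moments of the number of crossing clusters, we have
shown that this rule gives the lowest possible level.

Two questions remain open. For a general crossing event our construction is
wasteful, and we have not determined the lowest level. It would also be
interesting to know which boundary conditions single out a given crossing
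probability among the solutions of its equation, as Watts' conditions do for
$\Pi_{hv}$.

\end{document}
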